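\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\sU}{\mathscr U}
\newcommand{\rL}{\mathrm L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oo}{\mathbin{\bar\otimes}}
\newcommand{\ca}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
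\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{W$^*$-superrigid groups that are not C$^*$-superrigid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the von Neumann algebra of a group can determine the group when its reduced $C^*$-algebra does not. We construct a continuum of pairwise nonisomorphic icc groups, each determined among all groups by its II$_1$ factor, whose complex group rings are all $*$-isomorphic. The isomorphisms extend to the reduced and to the full $C^*$-algebras. In particular, icc groups with isomorphic reduced $C^*$-algebras need not have isomorphic von Neumann algebras.

The groups are semidirect products built from lattices in $p$-adic vector spaces. To prove their rigidity, we describe all groups whose von Neumann algebra is the crossed product by a free co-induced action of an icc hyperbolic group with property (T).
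\end{abstract}

\section{Introduction}

The left regular representation $(u_g)_{g\in G}$ of a countable group $G$ generates three $*$-algebras,
\[
\mathbb C[G]\subseteq C_r^*(G)\subseteq \rL(G).
\]
They are its linear span, the norm closure of the span and the weak closure of the span. All three carry the \emph{canonical trace}, which vanishes on $u_g$ for $g\neq1$. The algebra $\rL(G)$ is a II$_1$ factor precisely when $G$ is \emph{icc}, meaning that $G$ is infinite and has no finite conjugacy class other than $\{1\}$. As in \cite{AMCF26}, we call $G$ \emph{ring-superrigid}, \emph{$C^*$-superrigid} or \emph{$W^*$-superrigid} if every group whose corresponding algebra is $*$-isomorphic to that of $G$ is itself isomorphic to $G$.

For amenable groups, experience suggests that the smaller algebra remembers more. All icc amenable groups have the same von Neumann algebra \cite{Co76}, whereas torsion free abelian groups \cite{Sc74} and finitely generated torsion free two-step nilpotent groups \cite{ER18} are $C^*$-superrigid.

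In the nonamenable case, the first icc $W^*$-superrigid groups were found by Ioana, Popa and Vaes \cite{IPV13}. Further examples include left-right wreath products \cite{BV14} and wreath-like products with property (T) \cite{CIOS23}. Chifan and Ioana \cite{CI18} obtained the first nonamenable $C^*$-superrigid groups by deducing one property from the other. If $G$ has trivial amenable radical, then $C_r^*(G)$ has a unique trace \cite{BKKO17}, so an isomorphism $C_r^*(G)\cong C_r^*(H)$ extends to the von Neumann algebras. For such groups, $W^*$-superrigidity implies $C^*$-superrigidity; see also \cite{CDD23,CD26}. Ariza Mej\'ia, Chifan and Fern\'andez Quero \cite{AMCF26} showed that the converse fails, by constructing nonamenable groups that are $C^*$-superrigid and not $W^*$-superrigid.

This leaves the following question: \emph{is every $W^*$-superrigid group $C^*$-superrigid?} The unique trace argument does not apply to the groups of \cite{IPV13,BV14,CIOS23}, which have infinite abelian normal subgroups. The recent examples of Curda, Hua and Slutsky \cite{CHS26}, which show that many free products are not $C^*$-superrigid, do not decide it either. Their isomorphisms preserve the trace, so those groups are not $W^*$-superrigid. To our knowledge, it was not even known whether two icc groups with isomorphic reduced $C^*$-algebras must have isomorphic von Neumann algebras. We answer both questions in the negative.

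\begin{thm}\label{main}
There are $2^{\aleph_0}$ pairwise nonisomorphic countable icc groups, all of them $W^*$-superrigid, whose reduced $C^*$-algebras are all isomorphic. Their full $C^*$-algebras, and their complex group rings, are also all $*$-isomorphic.
\end{thm}

\noindent Thus a $W^*$-superrigid group need be neither $C^*$-superrigid nor ring-superrigid. Together with \cite{AMCF26}, this shows that $W^*$-superrigidity and $C^*$-superrigidity are independent properties of nonamenable icc groups.

\subsection{Main results}

We first describe the groups. Let $\mathbb P$ be the set of primes.

\begin{defn}\label{groups}
Fix the following data.
\begin{enumerate}
\item[(i)] An infinite torsion free hyperbolic group $\Gamma$ with property (T), for instance a torsion free cocompact lattice in $\mathrm{Sp}(2,1)$.
\item[(ii)] A free subgroup $\Lambda<\Gamma$ of infinite rank and infinite index, such that $\Gamma$ acts faithfully on $\Gamma/\Lambda$ and $[\Lambda:\Lambda\cap g\Lambda g^{-1}]=\infty$ for all $g\in\Gamma\setminus\Lambda$. It exists by Lemma \ref{pair}.
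\item[(iii)] For $p\in\mathbb P$, the decreasing chain of lattices in $\mathbb Q_p^7$ given by
\[
L_p^0=\Z_p^3\oplus\Z_p^4,\qquad L_p^1=p\Z_p^3\oplus\Z_p^4,\qquad L_p^{j+2}=pL_p^j\quad(j\geq0),
\]
and the compact group $C_p<\mathrm{GL}_7(\Z_p)$ of all elements that preserve each $L_p^j$.
\item[(iv)] A homomorphism $\rho\colon\Lambda\to C=\prod_pC_p$ with dense image. It exists because $C$ is separable and $\Lambda$ is free of infinite rank.
\end{enumerate}
For $\eps\in\{0,1\}^{\mathbb P}$, let $\Lambda$ act through $\rho$ on the compact abelian group $K_\eps=\prod_pL_p^{\eps_p}$, and hence on its dual $\widehat K_\eps\cong(\mathbb Q/\Z)^7$. Set
\[
N_\eps=\Z[\Gamma]\otimes_{\Z[\Lambda]}\widehat K_\eps,\qquad G_\eps=N_\eps\rtimes\Gamma .
\]
\end{defn}

\noindent These groups are icc and pairwise nonisomorphic (Lemma \ref{basic}). Each of them is recovered from any amplification of its factor.

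\begin{thm}\label{Wrigid}
Let $\eps\in\{0,1\}^{\mathbb P}$, let $t>0$ and let $H$ be any group. If $\rL(G_\eps)^t\cong\rL(H)$, then $t=1$ and $H\cong G_\eps$.
\end{thm}

\noindent The smaller algebras do not depend on $\eps$.

\begin{thm}\label{Cflex}
For all $\eps,\eps'\in\{0,1\}^{\mathbb P}$ there is a $*$-isomorphism $\mathbb C[G_\eps]\to\mathbb C[G_{\eps'}]$ that extends to $*$-isomorphisms $C_r^*(G_\eps)\to C_r^*(G_{\eps'})$ and $C^*(G_\eps)\to C^*(G_{\eps'})$.
\end{thm}

\begin{cor}\label{traces}
There is a separable unital $C^*$-algebra with a continuum of faithful traces, each of them the canonical trace for some realization of the algebra as the reduced $C^*$-algebra of an icc group, whose GNS closures are pairwise not stably isomorphic.
\end{cor}

\noindent The analytic part of Theorem \ref{Wrigid} is the following statement, in which the subgroup and its action are arbitrary. We abbreviate probability measure preserving to p.m.p., and give compact groups their Haar probability measure.

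\begin{thm}\label{structure}
Let $\Gamma$ be an icc hyperbolic group with property (T), and let $\Gamma\ca(X,\mu)$ be an essentially free action co-induced from a p.m.p.\ action of an infinite index subgroup. Suppose that $(\rL^\infty(X)\rtimes\Gamma)^t\cong\rL(H)$ for a group $H$ and some $t>0$. Then $t=1$ and $H\cong\Sigma\rtimes\Gamma$, where $\Sigma$ is abelian and the p.m.p.\ action $\Gamma\ca\widehat\Sigma$ is conjugate to $\Gamma\ca X$.
\end{thm}

\noindent Our construction can be compared with the mechanism of \cite{AMCF26}. There, the von Neumann algebra of an infinite direct sum absorbs an amenable summand in its tail. Deformation/rigidity confines the ambiguity to that tail, and the trace theorem of \cite{BKKO17} shows that the $C^*$-algebra forbids it. Here the two algebras play the opposite roles. A $p$-adic lattice is a point together with an infinite tail of shells, and shifting every second shell gives an equivariant homeomorphism $L_p^0\to L_p^1$. The $C^*$-algebra does not notice the shift. The trace does, because the shells have different masses. Theorem \ref{structure} reduces the von Neumann algebraic problem to measured actions, and the largest shell then determines the addition of the lattice. The theorem of \cite{BKKO17} is used again, this time to locate a Cartan subalgebra of $\rL(H)$ inside the amenable radical of $H$.

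Theorem \ref{structure} is modeled on \cite[Theorem 8.2]{IPV13}, which treats generalized Bernoulli actions with amenable stabilizers. Co-induced constructions were used for $W^*$-superrigidity in \cite{CDD23} and by Donvil and Vaes \cite{DV25}. The idea of making a compact base rigid by letting the stabilizer act on it comes from the latter paper. Recovering subgroups from an intertwining of the comultiplication goes back to Ioana \cite{Io12}. The proof of Proposition \ref{radical} combines projections of the kind introduced in \cite{HPV13} with the point of view of \cite{BDL16} on amenable random subgroups. Nonlinear conjugacies between dual actions are a known source of isomorphic group factors \cite{IPV13,Zh26}. In those works the conjugacy preserves the Haar measure, and here it is essential that it does not.

\paragraph{Outline of the paper.} Section \ref{sec:groups} contains the group theoretic facts and shows that the measured action $\Lambda\ca K_\eps$ determines the group structure of $K_\eps$. Section \ref{sec:prelim} states the results that we quote from the theory of von Neumann algebras. Theorems \ref{structure} and \ref{Wrigid} are proved in Section \ref{sec:W}. The remaining statements are proved in Section \ref{sec:C}.

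\section{Preliminaries on co-induced groups}\label{sec:groups}

\subsection{The stabilizer}

\begin{lem}\label{pair}
Every group $\Gamma$ as in Definition \ref{groups}(i) has a subgroup $\Lambda$ as in Definition \ref{groups}(ii).
\end{lem}

\begin{proof}
By \cite[Theorem C]{Ka99}, a noncyclic torsion free hyperbolic group contains a malnormal free subgroup $F=\langle a,b\rangle$ of rank two. The normal closure $F_0$ of $b$ in $F$ is free on the elements $b_n=a^nba^{-n}$, $n\in\Z$. For $S\subset\Z$ put $F_S=\langle b_n:n\in S\rangle$. Let $S=\{1,2,4,8,\dots\}$ and $\Lambda=F_S$.

Property (T) implies that $\Lambda$ has infinite index and that $F\neq\Gamma$. For $g\in\Gamma\setminus F$ we have $\Lambda\cap g\Lambda g^{-1}=\{1\}$. In particular the action on $\Gamma/\Lambda$ is faithful.

Now let $g=ha^k\in F$, with $h\in F_0$, and suppose that $g\Lambda g^{-1}=hF_{S+k}h^{-1}$ contains a finite index subgroup of $\Lambda$. Passing to the abelianization of $F_0$ gives $S\subset S+k$, which forces $k=0$. The free factor $\Lambda$ is malnormal in $F_0$, so $g=h\in\Lambda$.
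\end{proof}

\subsection{The base}\label{sec:base}

Fix $\eps$ and write $K=K_\eps$, $K_p=L_p^{\eps_p}$ and $K_p^+=L_p^{\eps_p+1}$. Then $pK_p\subset K_p^+\subset K_p$, and $K_p/K_p^+$ is an $\mathbb F_p$-vector space of dimension $d_p=3+\eps_p$. The group $C_p$ consists of all $\Z_p$-linear automorphisms of $K_p$ that preserve $K_p^+$. We view $K$ as a free module over $\widehat\Z=\prod_p\Z_p$, and we write $m$ for Haar probability measures.

For $1\leq r\leq3$, let $O_r\subset K^r$ be the compact set of $r$-tuples whose images in $K_p/K_p^+$ are linearly independent for every $p$.

\begin{lem}\label{orbits}
The following hold.
\begin{enumerate}
\item[(a)] The group $C$ acts transitively on $O_1$, $O_2$ and $O_3$. Every tuple in these sets is part of a $\widehat\Z$-basis of $K$.
\item[(b)] If $(x,y)\in O_2$, then some element of $C$ has fixed point set $\widehat\Z x+\widehat\Z y$ in $K$.
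\item[(c)] We have $m(O_1)>1/2$ and $m(O_2)>1/2$.
\item[(d)] The smallest order of a nontrivial $\Lambda$-invariant $p$-subgroup of $\widehat K$ is $p^{d_p}$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a $\Z_p$-basis $e_1,\dots,e_7$ of $K_p$ \emph{adapted} if $K_p^+$ is spanned by $pe_1,\dots,pe_{d_p},e_{d_p+1},\dots,e_7$. Any two adapted bases differ by an element of $C_p$. By Nakayama's lemma, a tuple that is independent in $K_p/K_p^+$ is the initial part of an adapted basis. This proves (a). For (b), complete $(x,y)$ to an adapted basis at each prime and change the signs of the other five vectors. For (c), we have
\[
m(O_1)\geq m(O_2)=\prod_p(1-p^{-d_p})(1-p^{1-d_p})\geq\frac1{\zeta(3)\zeta(2)}>\frac12 .
\]
For (d), note that $K_p\setminus K_p^+$ is one $C_p$-orbit and generates $K_p$. So every proper closed $C_p$-invariant subgroup of $K_p$ lies in $K_p^+$. The assertion follows by duality, since $\rho(\Lambda)$ is dense in $C$.
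\end{proof}

\begin{prop}\label{local}
Let $\Lambda$ act by automorphisms on a countable abelian group $B$. If the p.m.p.\ actions $\Lambda\ca\widehat B$ and $\Lambda\ca K$ are conjugate, then $B\cong\widehat K$ as $\Lambda$-modules.
\end{prop}

\begin{proof}
Put $Y=\widehat B$ and use the conjugacy to identify $\rL(B)=\rL^\infty(Y)$ with $\rL^\infty(K)$. The group $C$ acts on this algebra continuously for the $2$-norm. The canonical unitaries of $\rL(B)$ form a closed discrete set, which the dense subgroup $\rho(\Lambda)$ preserves. Hence $C$ acts on $B$ by automorphisms with open stabilizers, and so it acts continuously on $Y$. The action of $\Lambda$ on $Y$ is the one induced by $\rho$. We obtain a Borel isomorphism of probability spaces $\theta_0\colon K\to Y$, defined up to null sets, with $\theta_0\circ c=c\circ\theta_0$ almost everywhere for each $c\in C$.

By Fubini's theorem there is $x_0\in O_1$ such that $y_0=\theta_0(x_0)$ satisfies $\theta_0(cx_0)=cy_0$ for almost every $c\in C$. The map $c\mapsto cx_0$ sends Haar measure to the normalized restriction of $m$ to $O_1$. Fix $s\in C$ and compare $\theta_0(csx_0)=csy_0$ with $\theta_0(cx_0)=cy_0$ for almost every $c$. Since $\theta_0$ is injective on a conull set, $sx_0=x_0$ holds if and only if $sy_0=y_0$. Therefore
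\[
\theta\colon O_1\to Y,\qquad\theta(cx_0)=cy_0,
\]
is a continuous injective equivariant map that agrees with $\theta_0$ almost everywhere. By Lemma \ref{orbits}(c), both $\theta(O_1)$ and $(\theta\times\theta)(O_2)$ have measure greater than $1/2$.

\begin{claim}\label{additive}
For all $(x,y)\in O_2$ we have $\theta(x+y)=\theta(x)+\theta(y)$.
\end{claim}

\noindent\emph{Proof of Claim \ref{additive}.} The pairs in $Y\times Y$ whose sum lies in $\theta(O_1)$ form a set of measure greater than $1/2$, which must meet $(\theta\times\theta)(O_2)$. By transitivity, $\theta(x)+\theta(y)\in\theta(O_1)$ for every $(x,y)\in O_2$. So we can define a $C$-equivariant map
\[
z\colon O_2\to O_1,\qquad z(x,y)=\theta^{-1}\big(\theta(x)+\theta(y)\big).
\]
By Lemma \ref{orbits}(b), $z(x,y)=\alpha x+\beta y$ with $\alpha,\beta\in\widehat\Z$, and by transitivity $\alpha$ and $\beta$ do not depend on the pair. Since $z(x,y)=z(y,x)$, we have $\alpha=\beta$. Since $z$ takes values in $O_1$, the scalar $\alpha$ is a unit. For $(x,y,w)\in O_3$, the pairs $(z(x,y),w)$ and $(x,z(y,w))$ thus lie in $O_2$. Associativity in $Y$ gives
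\[
\alpha\big(\alpha(x+y)+w\big)=\alpha\big(x+\alpha(y+w)\big).
\]
Comparing the coefficients of $x$ yields $\alpha^2=\alpha$, so $\alpha=1$. \hfill$\blacksquare$

\medskip
It remains to extend $\theta$ to $K$. Say that $x\in K$ is \emph{generic} for a set $S\subset K$ with $|S|\leq2$ if, for every $p$, the image of $x$ in $K_p/K_p^+$ is outside the span of the image of $S$. Since $d_p\geq3$ and a vector space is never the union of two proper subspaces, any two such sets have a common generic element.

For $a\in K$, choose $x$ generic for $\{a\}$. Then $x$ and $a+x$ lie in $O_1$, and we put
\[
\varphi(a)=\theta(a+x)-\theta(x).
\]
If $x''$ is generic for $\{a,x\}$, then $(x,x''-x)$ and $(a+x,x''-x)$ lie in $O_2$. Claim \ref{additive} shows that $x''$ and $x$ give the same value. Given two choices $x$ and $x'$, we take $x''$ generic for both $\{a,x\}$ and $\{a,x'\}$, and conclude that $\varphi$ is well defined. It is $C$-equivariant, and it extends $\theta$ by Claim \ref{additive}. If $x$ is generic for $\{a,b\}$, then $b+x$ is generic for $\{a\}$, and
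\[
\varphi(a+b)=\big(\theta(a+b+x)-\theta(b+x)\big)+\big(\theta(b+x)-\theta(x)\big)=\varphi(a)+\varphi(b).
\]
Subtraction is a continuous surjection of compact spaces $O_1\times O_1\to K$, and $\varphi(x'-x)=\theta(x')-\theta(x)$. Hence $\varphi$ is continuous. It is injective because $\theta$ is. It is surjective because its image is a closed subgroup of measure greater than $1/2$. The dual of $\varphi$ is the required isomorphism.
\end{proof}

\subsection{The groups}

If $\Lambda<\Gamma$ and $\Lambda$ acts on a space $Z$, the \emph{co-induced action} of $\Gamma$ is the action on
\begin{equation}\label{coind}
\{f\colon\Gamma\to Z\ :\ f(g\lambda)=\lambda^{-1}f(g)\text{ for all }g\in\Gamma,\ \lambda\in\Lambda\}
\end{equation}
given by $(g\cdot f)(g')=f(g^{-1}g')$. A choice of coset representatives identifies this space with $Z^{\Gamma/\Lambda}$. If $\Lambda\ca Z$ is p.m.p., we use the product measure. The co-induced action is then p.m.p., and it is weakly mixing when $\Lambda$ has infinite index.

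We return to Definition \ref{groups}. Put $I=\Gamma/\Lambda$, let $i_0=\Lambda\in I$, and let $\Gamma_i$ be the stabilizer of $i\in I$. Condition (ii) says that
\begin{equation}\label{infinite}
\text{the orbit }\Gamma_i\cdot j\text{ is infinite whenever }i\neq j.
\end{equation}
We have $N_\eps=\bigoplus_{i\in I}N_{\eps,i}$, where $N_{\eps,g\Lambda}=g\otimes\widehat K_\eps$. The pairing $\langle g\otimes\chi,f\rangle=\chi(f(g))$ identifies the dual action $\Gamma\ca X_\eps=\widehat N_\eps$ with the action co-induced from $\Lambda\ca K_\eps$. In particular $\rL(G_\eps)=\rL^\infty(X_\eps)\rtimes\Gamma$.

\begin{lem}\label{basic}
The following hold.
\begin{enumerate}
\item[(a)] The p.m.p.\ action $\Gamma\ca X_\eps$ is essentially free and ergodic, and $G_\eps$ is icc.
\item[(b)] An element of $N_\eps$ has a finite $\Gamma_i$-orbit if and only if it lies in $N_{\eps,i}$.
\item[(c)] If $G_\eps\cong G_{\eps'}$, then $\eps=\eps'$.
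\end{enumerate}
\end{lem}

\begin{proof}
(a) A nontrivial $g\in\Gamma$ moves some $i\in I$. On the fixed point set of $g$, the coordinate $gi$ is a fixed function of the coordinate $i$. This set is null, since the two coordinates are independent and nonatomic. The action is weakly mixing, so $\rL(G_\eps)$ is a II$_1$ factor.

(b) The compact group $C$ has finite orbits in the discrete group $\widehat K_\eps$, which gives one implication. If an element has a finite $\Gamma_i$-orbit, then so does every point of its support, and \eqref{infinite} gives the other implication.

(c) Let $\pi\colon G_\eps\to G_{\eps'}$ be an isomorphism. As $N_\eps$ is the set of torsion elements of $G_\eps$, we have $\pi(N_\eps)=N_{\eps'}$. So there is $\alpha\in\mathrm{Aut}(\Gamma)$ with $\pi(g\cdot n)=\alpha(g)\cdot\pi(n)$ for $g\in\Gamma$ and $n\in N_\eps$.

Take $0\neq n\in N_{\eps,i_0}$ and a point $j$ in the support of $\pi(n)$. By (b), a finite index subgroup of $\alpha(\Lambda)$ lies in $\Gamma_j$. The same argument for $\pi^{-1}$ gives $k\in I$ such that a finite index subgroup of $\alpha^{-1}(\Gamma_j)$ lies in $\Gamma_k$. Then $k=i_0$ by \eqref{infinite}, so $\alpha(\Lambda)$ and $\Gamma_j$ are commensurable. By (b), $\pi(N_{\eps,i_0})=N_{\eps',j}$. Taking the stabilizers in $\Gamma$ of these two subgroups gives $\alpha(\Lambda)=\Gamma_j$. Lemma \ref{orbits}(d) now yields $p^{3+\eps_p}=p^{3+\eps'_p}$ for every $p$.
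\end{proof}

\section{Preliminaries on von Neumann algebras}\label{sec:prelim}

All tracial von Neumann algebras have separable predual, and all subalgebras are unital. We write $\sU(\M)$ for the unitary group of $\M$ and $E_\Q$ for the trace preserving conditional expectation onto a subalgebra $\Q$. The basic construction $\langle\M,e_\Q\rangle$ carries its usual semifinite trace $\Tr$. A subalgebra is \emph{regular} if its normalizer generates $\M$, and \emph{Cartan} if it is also maximal abelian. Relative amenability is meant in the sense of \cite{OP10}. For a group $H$, we write $(v_h)_{h\in H}$ for the canonical unitaries, $C_H(S)$ for the centralizer of $S\subset H$, and $\Rad(H)$ for the largest amenable normal subgroup.

\subsection{Intertwining-by-bimodules}

\begin{thm}[{\cite[Theorem 2.1, Corollary 2.3]{Po06b}}]\label{popa}
For subalgebras $\D,\Q$ of a tracial von Neumann algebra $\M$, the following are equivalent, and are denoted by $\D\prec\Q$.
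\begin{enumerate}
\item[(a)] There are projections $p\in\D$ and $q\in\Q$, a normal $*$-homomorphism $\phi\colon p\D p\to q\Q q$ and a nonzero partial isometry $v\in q\M p$ with $\phi(x)v=vx$ for all $x\in p\D p$.
\item[(b)] No sequence $a_n\in\sU(\D)$ satisfies $\|E_\Q(xa_ny)\|_2\to0$ for all $x,y\in\M$.
\item[(c)] The algebra $\D'\cap\langle\M,e_\Q\rangle$ contains a nonzero projection of finite trace.
\end{enumerate}
\end{thm}

\noindent We shall use the following standard facts.
\begin{enumerate}
\item[(I1)] If $\D\prec\Q$, then $\Q'\cap\M\prec\D'\cap\M$ \cite[Lemma 3.5]{Va08}.
\item[(I2)] If $\D$ and $\Q$ are Cartan subalgebras of a II$_1$ factor and $\D\prec\Q$, then they are unitarily conjugate \cite[Theorem A.1]{Po06a}.
\item[(I3)] The relation $\D\prec\Q$ persists when $\D$ is made smaller or $\Q$ is made larger. If $\M=\rL(H)$ and $\D\prec\rL(H_1)$, then $\D\prec\rL(H_2)$ for every finite index subgroup $H_2<H_1$. Both statements follow from (b).
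\item[(I4)] Let $H_0<H$ and suppose that $\rL(H_0)\prec\A$ for an abelian subalgebra $\A\subset\rL(H)$. By (a), $\rL(H_0)$ has a nonzero type I direct summand. By \cite{Kan69,Sm72}, the FC-center of $H_0$, which is the union of its finite conjugacy classes, then has finite index in $H_0$ and has finite commutator subgroup. In particular $H_0$ is amenable.
\end{enumerate}

\subsection{Normalizers and cocycles}

\begin{thm}[{\cite[Theorem 1.4]{PV14}}]\label{PV}
Let a hyperbolic group $\Gamma$ act on a tracial von Neumann algebra $\B$, preserving the trace. Let $q\in\B\rtimes\Gamma$ be a projection and $\D\subset q(\B\rtimes\Gamma)q$ an amenable subalgebra. Then either $\D\prec\B$, or the algebra generated by the normalizer of $\D$ is amenable relative to $\B$.
\end{thm}

\noindent Here $\prec$ has its usual meaning for subalgebras of corners. Let $\Gamma\ca X$ be free, ergodic and p.m.p., with $\Gamma$ infinite and hyperbolic, and let $t>0$. Put $n=\lceil t\rceil$, let $\mathbb D_n\subset\mathbb M_n(\mathbb C)$ be the diagonal, and choose a projection $e\in\rL^\infty(X)\otimes\mathbb D_n$ of unnormalized trace $t$. We realize the amplification and its Cartan subalgebra as
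\begin{equation}\label{amp}
\P=e\big((\rL^\infty(X)\rtimes\Gamma)\otimes\mathbb M_n(\mathbb C)\big)e,\qquad\A=(\rL^\infty(X)\otimes\mathbb D_n)e .
\end{equation}

\begin{cor}\label{PVamp}
Let $\cS$ be a tracial von Neumann algebra and $\D\subset\cS\oo\P$ an amenable subalgebra. Then either $\D\prec\cS\oo\A$, or the algebra generated by the normalizer of $\D$ is amenable relative to $\cS\otimes1$.
\end{cor}

\begin{proof}
Apply Theorem \ref{PV} with $\B=\cS\oo\rL^\infty(X)\otimes\mathbb M_n(\mathbb C)$ and $q=1\otimes e$. In the first alternative, we may replace $\B$ by its finite index subalgebra $\cS\oo\rL^\infty(X)\otimes\mathbb D_n$. We may then replace it by $\cS\oo\A$, since by ergodicity finitely many translates of $e$ cover $X\times\{1,\dots,n\}$ up to a set of arbitrarily small measure. In the second alternative, $\B$ is amenable relative to $\cS\otimes1$, and relative amenability is transitive \cite[Proposition 2.4]{OP10}.
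\end{proof}

\noindent The next result is Drimbe's extension of Popa's cocycle superrigidity theorem \cite{Po07}.

\begin{thm}[{\cite[Theorem A]{Dr18}}]\label{CS}
Let $\Gamma$ have property (T), and let $\Gamma\ca X$ be co-induced from a p.m.p.\ action of an infinite index subgroup. Then every measurable cocycle on $\Gamma\times X$ with values in a countable group, or in $\mathbb T$, is cohomologous to a homomorphism.
\end{thm}

\subsection{Comultiplication and traces}

Let $H$ be a countable group. Define $\Delta\colon\rL(H)\to\rL(H)\oo\rL(H)$ by $\Delta(v_h)=v_h\otimes v_h$, and let $\varsigma$ be the flip automorphism of $\rL(H)\oo\rL(H)$. A comparison of Fourier coefficients shows that a unitary $u$ with $\Delta(u)=u\otimes u$ is one of the $v_h$.

\begin{lem}[{\cite[Proposition 7.2(4), Theorem 3.3]{IPV13}}]\label{IPV}
The following hold.
\begin{enumerate}
\item[(a)] If $\rL(H)$ is a nonamenable factor, then $\Delta(\rL(H))$ is not amenable relative to $\rL(H)\otimes1$.
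\item[(b)] Let $\Omega\in\sU(\rL(H)\oo\rL(H))$. Suppose that $\varsigma(\Omega)\in\mathbb T\Omega$ and that $(\Delta\otimes\id)(\Omega)(\Omega\otimes1)$ is a scalar multiple of $(\id\otimes\Delta)(\Omega)(1\otimes\Omega)$. Then $\Omega=\Delta(w^*)(w\otimes w)$ for some $w\in\sU(\rL(H))$.
\end{enumerate}
\end{lem}

\begin{thm}[{\cite[Theorem 4.1]{BKKO17}}]\label{BKKO}
Every tracial state on $C_r^*(H)$ vanishes on $v_s$ for all $s\in H\setminus\Rad(H)$.
\end{thm}

\section{W\texorpdfstring{$^*$}{*}-superrigidity of the groups \texorpdfstring{$G_\eps$}{G}}\label{sec:W}

\subsection{Cartan subalgebras and the amenable radical}

In this subsection, $H$ is any countable icc group, $\P=\rL(H)$, and $\A\subset\P$ is any Cartan subalgebra.

\begin{prop}\label{radical}
If $s\in H$ and $\A\prec\rL(C_H(s))$, then $s\in\Rad(H)$.
\end{prop}

\begin{proof}
We construct a trace on $C_r^*(H)$ that does not vanish on $v_s$. Fix an invariant mean on the abelian group $\sU(\A)$, and let $\Phi\colon\mathbb B(\ell^2H)\to\A'$ send $T$ to the mean of $a\mapsto aTa^*$. The map $\Phi$ is unital, positive and $\A'$-bimodular, and $\Phi(T)$ lies in the weakly closed convex hull of the operators $aTa^*$. For $E\subset H$, let $P_E$ be the projection onto $\ell^2E$ and put
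\[
\nu(E)=\langle\Phi(P_E)\delta_1,\delta_1\rangle .
\]
This is a finitely additive probability measure on $H$. For a subgroup $H_0<H$, let $d(H_0)$ be the supremum of $\nu(FH_0)$ over all finite sets $F\subset H$.

\begin{claim}\label{density}
We have $d(gH_0g^{-1})=d(H_0)$ for all $g\in H$. Moreover, $d(H_0)>0$ if and only if $\A\prec\rL(H_0)$.
\end{claim}

\noindent\emph{Proof of Claim \ref{density}.} Let $\mathcal N=\langle\P,e_{\rL(H_0)}\rangle$, and let $z(H_0)$ be the supremum of all finite trace projections in $\A'\cap\mathcal N$. It commutes with the normalizer of $\A$, so $z(H_0)\in\P'$. We show that
\begin{equation}\label{zsup}
z(H_0)=\sup_F\Phi(P_{FH_0}).
\end{equation}
Call the right side $z'$. The projections $P_{FH_0}$ lie in $\mathcal N$, have trace at most $|F|$, and increase to $1$. By lower semicontinuity of the trace, $\Tr(\Phi(T))\leq\Tr(T)$ for all positive $T\in\mathcal N$. So $\Phi(P_{FH_0})$ is a positive contraction of finite trace in $\A'\cap\mathcal N$, and therefore $z'\leq z(H_0)$. Conversely, let $f\in\A'\cap\mathcal N$ be a projection of finite trace. Then
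\[
\Tr\big(f(1-z')f\big)\leq\Tr\big(\Phi(f(1-P_{FH_0})f)\big)\leq\Tr\big(f(1-P_{FH_0})f\big),
\]
and the last term tends to $0$ as $F$ increases. Hence $z'f=f$, which proves \eqref{zsup}.

It follows that $d(H_0)=\langle z(H_0)\delta_1,\delta_1\rangle$. The vector $\delta_1$ defines a faithful trace on $\P'$, so the second assertion follows from Theorem \ref{popa}(c). For the first, let $r_g\in\P'$ be the unitary $\delta_h\mapsto\delta_{hg^{-1}}$. It conjugates $P_{FH_0}$ to $P_{Fg^{-1}(gH_0g^{-1})}$. Since $\Phi$ is $\P'$-bimodular, \eqref{zsup} gives $z(gH_0g^{-1})=r_gz(H_0)r_g^*$. These two projections of $\P'$ have the same trace. \hfill$\blacksquare$

\medskip
Regard $\nu$ as a Radon probability measure on the space $\beta H$ of ultrafilters on $H$. For $\omega\in\beta H$, put
\[
\Theta_\omega=\{k\in H:\text{the map }h\mapsto hkh^{-1}\text{ is constant on some set in }\omega\}.
\]
This is a subgroup of $H$. A finite set $S\subset H$ is contained in $\Theta_\omega$ exactly when some left coset of $C_H(S)$ belongs to $\omega$. The set of such $\omega$ is a countable union of clopen sets, and
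\begin{equation}\label{law}
\nu(\{\omega:S\subset\Theta_\omega\})=d(C_H(S)).
\end{equation}
Suppose that this number is positive. Then $\A\prec\rL(C_H(S))$ by Claim \ref{density}. Since $\rL(\langle S\rangle)$ commutes with $\rL(C_H(S))$ and $\A$ is maximal abelian, (I1) and (I3) give $\rL(\langle S\rangle)\prec\A$. By (I4), the group $\langle S\rangle$ is amenable. There are only countably many finite sets $S$, so $\Theta_\omega$ is amenable for almost every $\omega$.

The indicator function of an amenable subgroup $\Theta<H$ extends to a state on $C_r^*(H)$, namely the conditional expectation onto $C_r^*(\Theta)$ followed by the trivial character. Integrating over $\omega$ and using \eqref{law}, we obtain a state $\psi$ on $C_r^*(H)$ with $\psi(v_k)=d(C_H(k))$ for all $k\in H$. By Claim \ref{density}, $\psi$ is a trace and $\psi(v_s)>0$. Theorem \ref{BKKO} gives $s\in\Rad(H)$.
\end{proof}

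\begin{prop}\label{intorad}
If $\Delta(\A)\prec\P\oo\A$, then $\A\prec\rL(\Rad(H))$.
\end{prop}

\begin{proof}
Write $R=\Rad(H)$ and $H_R=\{(h,k)\in H\times H:h^{-1}k\in R\}$, a subgroup of $H\times H$. We first show that
\begin{equation}\label{commutant}
\Delta(\A)'\cap(\P\oo\P)\subset\rL(H_R).
\end{equation}
For $s\in H$, let $\mathcal H_s\subset\ell^2(H\times H)$ be the closed span of the vectors $v_h\otimes v_k$ with $h^{-1}k$ conjugate to $s$. These spaces, one for each conjugacy class, form an orthogonal decomposition into $\Delta(\P)$-bimodules. The bimodule $\mathcal H_s$ is generated by $\xi=1\otimes v_s$, and
\[
\langle\Delta(x)\xi\Delta(y),\xi\rangle=\tau\big(E_{\rL(C_H(s))}(x)y\big)\qquad(x,y\in\P),
\]
as one checks on canonical unitaries.

Let $s\notin R$. By Proposition \ref{radical}, there are $a_n\in\sU(\A)$ with $\|E_{\rL(C_H(s))}(xa_ny)\|_2\to0$ for all $x,y\in\P$. The formula above gives $\langle\Delta(a_n)\eta\Delta(a_n)^*,\eta'\rangle\to0$ for $\eta,\eta'$ of the form $\Delta(x)\xi\Delta(y)$, and then for all $\eta,\eta'\in\mathcal H_s$. So $\mathcal H_s$ has no nonzero $\Delta(\A)$-central vector. This proves \eqref{commutant}.

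The relative commutant of $\P\oo\A$ is $1\otimes\A$. Thus the hypothesis, (I1) and \eqref{commutant} give $1\otimes\A\prec\rL(H_R)$. For $a\in\A$ and $g,g',k,k'\in H$ we have
\[
\big\|E_{\rL(H_R)}\big((v_g\otimes v_k)(1\otimes a)(v_{g'}\otimes v_{k'})\big)\big\|_2=\big\|E_{\rL(R)}\big(v_{(gg')^{-1}k}\,a\,v_{k'}\big)\big\|_2 .
\]
A sequence in $\sU(\A)$ witnessing $\A\nprec\rL(R)$ would therefore witness $1\otimes\A\nprec\rL(H_R)$. Hence $\A\prec\rL(R)$.
\end{proof}

\subsection{Reconstruction of the semidirect product}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $\A\subset\P$ be as in \eqref{amp}, and identify $\P=\rL(H)$. Then $H$ is countable and icc, and $\P$ is a nonamenable factor. Put $R=\Rad(H)$.

\begin{claim}\label{cartan}
There is an abelian normal subgroup $\Sigma\lhd H$ such that $\rL(\Sigma)$ is unitarily conjugate to $\A$.
\end{claim}

\noindent\emph{Proof of Claim \ref{cartan}.} The algebra $\Delta(\A)$ is abelian, and its normalizer generates an algebra containing $\Delta(\P)$. Corollary \ref{PVamp} with $\cS=\P$, together with Lemma \ref{IPV}(a), gives $\Delta(\A)\prec\P\oo\A$. By Proposition \ref{intorad}, $\A\prec\rL(R)$.

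On the other hand, $\rL(R)$ is amenable and regular in $\P$. Corollary \ref{PVamp} with $\cS=\mathbb C$ gives $\rL(R)\prec\A$. Let $\Sigma$ be the FC-center of $R$. By (I4), it has finite index in $R$ and its commutator subgroup is finite. Both $\Sigma$ and its commutator subgroup are characteristic in $R$, hence normal in $H$. As $H$ is icc, $\Sigma$ is abelian. By (I3), $\A\prec\rL(\Sigma_0)$ for every finite index subgroup $\Sigma_0<\Sigma$.

An element of $\rL(\Sigma)'\cap\P$ has Fourier coefficients that are constant on $\Sigma$-conjugacy classes. It is therefore supported on those $h\in H$ for which $\Sigma\cap C_H(h)$ has finite index in $\Sigma$. For such $h$ we have $\A\prec\rL(C_H(h))$, so $h\in R$ by Proposition \ref{radical}. The centralizer of $h$ in $R$ has finite index, so $h\in\Sigma$. This shows that $\rL(\Sigma)$ is maximal abelian. It is also regular, and (I2) finishes the proof. \hfill$\blacksquare$

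\medskip
After a unitary conjugacy, we may assume that $\A=\rL(\Sigma)=\rL^\infty(Y)$, where $Y=\widehat\Sigma$. The group $\bar H=H/\Sigma$ acts on $Y$, and we denote this action by $*$. It is essentially free because $\A$ is maximal abelian. It is weakly mixing because all $\bar H$-orbits in $\Sigma\setminus\{1\}$ are infinite.

Let $\Gamma\times\Z/n\Z$ act on $\widetilde X=X\times\Z/n\Z$, equipped with the product of $\mu$ and the counting measure. We have two descriptions of the Cartan inclusion $\A\subset\P$. They identify $Y$, up to a scaling of the measure, with a subset of $\widetilde X$ of measure $t$. Under this identification, the $\bar H$-orbits are the intersections of $Y$ with the orbits of $\Gamma\times\Z/n\Z$. The next claim is the usual passage from cocycle superrigidity to orbit equivalence superrigidity; compare \cite{Po07}.

\begin{claim}\label{OE}
We have $t=1$. There are an isomorphism $\delta\colon\Gamma\to\bar H$ and an element $\psi$ of the full group of $\Gamma\ca X$ such that $\psi(gx)=\delta(g)*\psi(x)$ almost everywhere, for all $g\in\Gamma$.
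\end{claim}

\noindent\emph{Proof of Claim \ref{OE}.} We discard null sets without comment. By ergodicity, there is a measurable map $\psi_0\colon X\to Y$ that sends each $x$ into the orbit of $(x,0)$. The formula $\psi_0(gx)=c(g,x)*\psi_0(x)$ defines a cocycle with values in $\bar H$. By Theorem \ref{CS}, we can write $c(g,x)=b(gx)^{-1}\delta(g)b(x)$ for a homomorphism $\delta$ and a measurable map $b\colon X\to\bar H$. The map $\psi(x)=b(x)*\psi_0(x)$ still sends $x$ into the orbit of $(x,0)$, and it satisfies $\psi(gx)=\delta(g)*\psi(x)$.

Partition $X$ into countably many sets on each of which $\psi$ is given by a single element of $\Gamma\times\Z/n\Z$. Let $W$ be one of positive measure. Since $\psi$ is injective on $W$, the translates of $W$ under $\ker\delta$ are disjoint. Hence $\ker\delta$ is finite, and it is trivial because $\Gamma$ is icc.

Suppose that $r*\psi(x)=\psi(x')$ with $r\in\bar H$. Then $x'=gx$ for some $g\in\Gamma$, and freeness gives $r=\delta(g)$. Taking $r=1$ shows that $\psi$ is injective, so $Y_1=\psi(X)$ has measure $1$ in $\widetilde X$. It also follows that the sets $r*Y_1$, for $r\in\bar H/\delta(\Gamma)$, are disjoint. So $\delta(\Gamma)$ has finite index, and weak mixing forces $Y_1=Y$ and $\delta(\Gamma)=\bar H$. Thus $t=1$ and $n=1$, and $\psi$ lies in the full group. \hfill$\blacksquare$

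\medskip
Identify $\bar H$ with $\G\relax$\unskip{} the group $\Gamma$ through $\delta$, and write $\sigma$ for the resulting action of $\Gamma$ on $\A=\rL(\Sigma)$. By Claim \ref{OE}, $\Gamma\ca Y$ is conjugate to $\Gamma\ca X$. Conjugate the canonical unitaries of $\rL^\infty(X)\rtimes\Gamma$ by a unitary that implements $\psi$. This gives a representation $g\mapsto u_g\in\sU(\P)$ with $u_gau_g^*=\sigma_g(a)$ for $a\in\A$.

\begin{claim}\label{split}
The extension $1\to\Sigma\to H\to\Gamma\to1$ splits.
\end{claim}

\noindent\emph{Proof of Claim \ref{split}.} If $h\in H$ lifts $g$, then $v_hu_g^*$ commutes with $\A$ and so belongs to $\A$. Since $\Delta(\A)\subset\A\oo\A$, we get
\[
\Delta(u_g)=\omega_g(u_g\otimes u_g)\qquad\text{with }\omega_g\in\sU(\A\oo\A).
\]
The map $g\mapsto\omega_g$ is a cocycle for the diagonal action on $Y\times Y$. This action is co-induced from the square of the original base action. By Theorem \ref{CS}, there are $\Omega\in\sU(\A\oo\A)$ and a character $\chi$ of $\Gamma$ such that $\omega_g=\chi(g)\Omega^*(\sigma_g\otimes\sigma_g)(\Omega)$. After replacing $u_g$ by $\chi(g)u_g$, this reads
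\begin{equation}\label{grouplike}
\Omega\Delta(u_g)\Omega^*=u_g\otimes u_g\qquad(g\in\Gamma).
\end{equation}
As $\varsigma\circ\Delta=\Delta$, the unitary $\varsigma(\Omega)\Omega^*\in\A\oo\A$ commutes with every $u_g\otimes u_g$. It is a scalar by weak mixing. Similarly, both $(\Omega\otimes1)(\Delta\otimes\id)(\Omega)$ and $(1\otimes\Omega)(\id\otimes\Delta)(\Omega)$ conjugate
\[
(\Delta\otimes\id)\Delta(u_g)=(\id\otimes\Delta)\Delta(u_g)
\]
to $u_g\otimes u_g\otimes u_g$. They lie in the abelian algebra $\A\oo\A\oo\A$, so they agree up to a scalar, again by weak mixing.

Lemma \ref{IPV}(b), applied to the group $\Sigma$, gives $w\in\sU(\A)$ with $\Omega=\Delta(w^*)(w\otimes w)=(w\otimes w)\Delta(w^*)$. Now \eqref{grouplike} becomes
\[
\Delta(w^*u_gw)=w^*u_gw\otimes w^*u_gw .
\]
Hence $w^*u_gw=v_{\kappa(g)}$ for a homomorphism $\kappa\colon\Gamma\to H$. This unitary induces $\sigma_g$ on $\A$, so $\kappa(g)$ lifts $g$. \hfill$\blacksquare$

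\medskip
Thus $H\cong\Sigma\rtimes\Gamma$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Wrigid}]
The group $\Gamma$ is icc, being torsion free, hyperbolic and nonelementary. By Lemma \ref{basic}(a), Theorem \ref{structure} applies to $\Gamma\ca X_\eps$. So $t=1$ and $H\cong\Sigma\rtimes\Gamma$, and we can identify $\rL(\Sigma)=\rL(N_\eps)$ so that the traces and the actions of $\Gamma$ agree. It suffices to show that $\Sigma\cong N_\eps$ as $\Gamma$-modules.

For $i\in I$, let $\Sigma_i<\Sigma$ be the subgroup of elements with a finite $\Gamma_i$-orbit. In a permutation representation, the closed span of the finite dimensional subrepresentations is the $\ell^2$-space of the union of the finite orbits. Apply this to the representation of $\Gamma_i$ on $\ell^2\Sigma=\ell^2N_\eps$. By Lemma \ref{basic}(b), we get
\[
\rL(\Sigma_i)=\rL(N_{\eps,i})\qquad(i\in I).
\]
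These algebras generate $\rL(\Sigma)$, so the subgroups $\Sigma_i$ generate $\Sigma$. The algebras are also independent. If $s_1\cdots s_k=1$ with $s_l\in\Sigma_{j_l}$ for distinct $j_1,\dots,j_k\in I$, then $\prod_l\tau(v_{s_l})=1$, so every $s_l$ is trivial. Hence $\Sigma=\bigoplus_i\Sigma_i$. Since $g\cdot\Sigma_i=\Sigma_{gi}$, this means that
\[
\Sigma\cong\Z[\Gamma]\otimes_{\Z[\Lambda]}\Sigma_{i_0}.
\]
Finally, the equality $\rL(\Sigma_{i_0})=\rL(N_{\eps,i_0})$ shows that the p.m.p.\ actions of $\Lambda$ on $\widehat\Sigma_{i_0}$ and on $K_\eps$ are conjugate. Proposition \ref{local} gives $\Sigma_{i_0}\cong\widehat K_\eps$ as $\Lambda$-modules. Therefore $\Sigma\cong N_\eps$ and $H\cong G_\eps$.
\end{proof}

\section{Isomorphisms of group rings and C\texorpdfstring{$^*$}{*}-algebras}\label{sec:C}

We now shift the tail.

\begin{lem}\label{shift}
For every prime $p$ there is a $C_p$-equivariant homeomorphism $h_p\colon L_p^0\to L_p^1$.
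\end{lem}

\begin{proof}
The shells $S_j=L_p^j\setminus L_p^{j+1}$ are compact, open and $C_p$-invariant. Multiplication by $p$ is an equivariant homeomorphism $S_j\to S_{j+2}$. We have
\[
L_p^0=\{0\}\sqcup\bigsqcup_{j\geq0}S_j,\qquad L_p^1=\{0\}\sqcup\bigsqcup_{j\geq1}S_j .
\]
Define $h_p(0)=0$, and for $x\in S_j$ put $h_p(x)=px$ if $j$ is even and $h_p(x)=x$ if $j$ is odd. This is an equivariant bijection $L_p^0\to L_p^1$, continuous on each shell. It is continuous at $0$ because $h_p(L_p^j)\subset L_p^j$. By compactness it is a homeomorphism.
\end{proof}

\noindent The map $h_p$ does not preserve Haar probability measures. It fixes the shell $S_1$, which has mass $p^{-3}(1-p^{-4})$ in $L_p^0$ and mass $1-p^{-4}$ in $L_p^1$.

\begin{proof}[Proof of Theorem \ref{Cflex}]
At each prime take $h_p$, $h_p^{-1}$ or the identity, according to the values of $\eps_p$ and $\eps'_p$. The product is a $C$-equivariant homeomorphism $h\colon K_\eps\to K_{\eps'}$. In the model \eqref{coind}, the map $f\mapsto h\circ f$ is a $\Gamma$-equivariant homeomorphism $X_\eps\to X_{\eps'}$.

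The Fourier transform gives
\[
C_r^*(G_\eps)=C(X_\eps)\rtimes_r\Gamma,\qquad C^*(G_\eps)=C(X_\eps)\rtimes\Gamma,
\]
and likewise for $\eps'$. So the homeomorphism induces isomorphisms of both completions. Since $N_\eps$ is a torsion group, $X_\eps$ is profinite and $\mathbb C[N_\eps]$ is the algebra of locally constant functions on it. A homeomorphism preserves local constancy. Hence both isomorphisms restrict to the same $*$-isomorphism $\mathbb C[G_\eps]\to\mathbb C[G_{\eps'}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{traces}]
The groups $G_\eps$ are icc and pairwise nonisomorphic by Lemma \ref{basic}. Theorems \ref{Wrigid} and \ref{Cflex} give the other assertions of Theorem \ref{main}. For the corollary, use Theorem \ref{Cflex} to transport all the canonical traces to one of the algebras $C_r^*(G_\eps)$. The GNS closures are the factors $\rL(G_\eps)$. If $\rL(G_\eps)^t\cong\rL(G_{\eps'})$, then $G_\eps\cong G_{\eps'}$ by Theorem \ref{Wrigid}, so $\eps=\eps'$.
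\end{proof}

\begin{rem}
The groups $G_\eps$ have torsion and are not finitely generated. We do not know whether a torsion free or a finitely generated $W^*$-superrigid group can fail to be $C^*$-superrigid. By the unique trace argument, any such group has a nontrivial amenable radical. Note also that Theorem \ref{Wrigid} identifies the group $H$, as the definition of $W^*$-superrigidity requires. It does not assert that every isomorphism of the factors comes from a group isomorphism, a character and a unitary.
\end{rem}

\end{document}
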